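# No rigid Ising interface in almost every direction of ℤ³, at every temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tilted interfaces of the three-dimensional Ising model are conjectured to be rough at every temperature. Roughness has been proved only at very low temperature, for the nearest-neighbour model on tilted tori. We prove that for every finite-range ferromagnet on $\mathbb Z^3$ with positive nearest-neighbour couplings, at every temperature and for almost every slope, no boundary condition produces a rigid planar interface of that slope. Along explicit domains, tilted Dobrushin boundary conditions converge to $\frac12(\mu^++\mu^-)$. We deduce a conjecture recorded by Coquille: every mixture of the two pure phases is a limit of finite-volume states with deterministic boundary conditions.

## 1. Introduction

### 1.1 Setting

Let $\Omega=\{0,1\}^{\mathbb Z^3}$, where $1$ means plus. Fix symmetric, translation-invariant couplings $J_{vw}\ge0$ of finite range, positive for nearest neighbours. The inverse temperature is absorbed in $J$. For finite $\Lambda$ put
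$$H_\Lambda(\sigma)=\sum_{\{v,w\}\cap\Lambda\ne\emptyset}J_{vw}|\sigma_v-\sigma_w|.$$
Let $\gamma_\Lambda^\xi\propto e^{-H_\Lambda}$ be the Gibbs measure with boundary condition $\xi$, and let $F_\Lambda(\xi)$ be minus the logarithm of its partition function. Let $\partial\Lambda$ be the set of outside sites interacting with $\Lambda$. Changing one spin of $\partial\Lambda$ changes $F_\Lambda$ by at most a constant.

Write $\mathcal G$ for the set of Gibbs states, $\mu^\pm$ for the pure phases, $\rho^\pm=\mu^\pm(\sigma_0)$, and
$$\mathcal M=\{\lambda\mu^++(1-\lambda)\mu^-:0\le\lambda\le1\}.$$
Sites are written $v=(x,z)\in\mathbb Z^2\times\mathbb Z$, and $(\theta_v\sigma)_w=\sigma_{v+w}$. For a slope $p\in\mathbb R^2$ put
$$\ell_p(v)=z-p\cdot x,\qquad Q_R=[-R,R]^2\cap\mathbb Z^2,\qquad \Pi_R=Q_R\times\mathbb Z .$$

### 1.2 Previous results

Dobrushin [5] and van Beijeren [17] proved that horizontal interfaces of the nearest-neighbour model are rigid at low temperature. Messager and Miracle-Solé [11] conjectured that no other planes occur as rigid interfaces; see also [4, §1.1.2] and [10, §1.1].

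- For integer-valued height functions with convex nearest-neighbour interaction, Sheffield [16] proved delocalization at every irrational slope. His proof uses planarity and does not cover Ising interfaces, which have overhangs.
- For the Ising model, the best result is due to Laslier and Lubetzky [10] (November 2026). For the nearest-neighbour model on tilted tori and each slope with two nonzero components, they prove a Gaussian free field limit for all sufficiently large $\beta$. Their proof is perturbative around the dimer model. As they note, even qualitative roughness was unknown before their work.
- Coquille [4, §1.1.2] records the conjecture that on $\mathbb Z^3$ every element of $\mathcal M$ is a weak limit with deterministic boundary conditions. She observes that at low temperature this would follow from the conjectured fluctuations of tilted interfaces.

I know of no earlier delocalization theorem for tilted Ising interfaces outside the perturbative regime.

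### 1.3 New results

A **planar family of slope $p$** is a measurable map $\mathbb R\ni s\mapsto\mu_s\in\mathcal G$, defined up to null sets, such that
$$\theta_v\mu_s=\mu_{s-\ell_p(v)}\qquad\text{for all $v$ and almost every }s. \tag{1.1}$$
One should think of $\mu_s$ as a state with an interface near the plane $\{\ell_p=s\}$. For example, the translates of the Dobrushin state form a nonconstant planar family of slope $0$.

**Theorem 1.** *For every $J$ there is a Lebesgue-null set $N\subset\mathbb R^2$ such that, for $p\notin N$, every planar family of slope $p$ is constant and equal to an element of $\mathcal M$.*

Call $p$ *totally irrational* if $1$ and the two components of $p$ are rationally independent. We include all other slopes in $N$. Let $\operatorname{dist}$ metrize weak convergence.

**Theorem 2 (arbitrary boundary conditions).** *Let $p\notin N$, $s_n\in\mathbb R$ and $h_n\to\infty$. Let $\alpha_n$ be any probability measures satisfying the DLR equations in $\{v\in\Pi_n:|\ell_p(v)-s_n|\le h_n\}$. Then for every $K$,*
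$$\frac1{n^2}\sum_{v\in\Pi_n,\ |\ell_p(v)-s_n|\le K}\operatorname{dist}(\theta_v\alpha_n,\mathcal M)\longrightarrow0 .$$

This covers the boxes $Q_n\times[-Cn,Cn]$, $C>\|p\|_1$, with tilted Dobrushin boundary conditions. Averaged along the plane, the change of magnetization across any bounded distance tends to zero. It also shows that no $\alpha\in\mathcal G$ satisfies $\liminf_{\ell_p(v)\to-\infty}\alpha(\sigma_v)>\limsup_{\ell_p(v)\to+\infty}\alpha(\sigma_v)$.

In lens-shaped domains no averaging is needed. For integers $h_n\to\infty$ with $h_n=o(n)$, put
$$f_n(x)=h_n(1-|x|/n)_+,\qquad D_n=\{v:|\ell_p(v)|<f_n(x)\}.$$
Let $\gamma_n$ be the Gibbs measure in $D_n$ with the tilted Dobrushin boundary condition $\mathbf 1\{\ell_p\le0\}$.

**Theorem 3.** *Let $p\notin N$.*

1. *If the distance from $v_n$ to $D_n^c$ tends to infinity, every limit point of $\theta_{v_n}\gamma_n$ lies in $\mathcal M$. Moreover $\gamma_n\to\frac12(\mu^++\mu^-)$.*
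2. *Every element of $\mathcal M$ is such a limit. In particular, the conjecture recorded by Coquille holds at every temperature.*

**Scope.** The set $N$ depends on $J$ and is not explicit. I do not prove the Messager–Miracle-Solé conjecture for every slope, and I obtain no rate for the fluctuations. In its own regime, [10] gives much finer information.

### 1.4 Method

The starting point is the idea of Cao, Gyllenberg and Wang [3], which builds on Ogiwara and Matano [12]. In a monotone skew-product system, one compares a stable object $u$ with a translate $gu$ through $u\wedge gu$. This shows that the group orbit is a point or a totally ordered line. Here the base flow is the irrational rotation of the offset $s$, and minimality of free energy replaces stability. Related orderings appear in [1, 16].

Assume from now on that $\mu^+\ne\mu^-$, since otherwise Theorems 1–3 are trivial. Let $\mathcal P_p$ be the convex set of planar families. A **front** is an extreme point of $\mathcal P_p$ that is stochastically nondecreasing and right-continuous in $s$, with $\mu_s\to\mu^\pm$ as $s\to\pm\infty$.

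**Theorem 4 (symmetric or totally ordered).** *Let $p$ be totally irrational. Every extreme point of $\mathcal P_p$ is the constant $\mu^+$, the constant $\mu^-$, a front, or the spin flip of a front. Any two fronts differ by a shift of $s$.*

The total order lets us encode a front as a real-valued field, whose free energy is a convex functional. From three fronts with slopes within distance $g$, we build interfaces carrying arbitrary patterns of bumps of height about $k$ and width about $k/g$. At a slope where the surface tension is twice differentiable, each bump costs $O(k^2)$. But each bump stores a positive amount of information, independent of $k$. For small $k$ this is impossible.

The sequential coupling in Section 2 is in the spirit of the proofs of discrete Prékopa–Leindler inequalities in [7, 9], and of the perturbation formula in [8]. Two-sided deformations are classical in Mermin–Wagner arguments [13]. The idea that submodularity makes arbitrary patterns cheap comes from Razborov [15].

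We use the following facts; see [6] for the first two.

- **(F1)** $\gamma_\Lambda^\xi$ is nondecreasing in $\xi$ for the stochastic order $\preceq$, and $\mu^-\preceq\alpha\preceq\mu^+$ for $\alpha\in\mathcal G$. Comparable measures have a monotone coupling. Hence their total variation distance on a finite set is at most the sum of the differences of their one-point functions.
- **(F2)** Conditioning a Gibbs state on a tail event gives a Gibbs state, and extremal states are tail trivial. The set $\mathcal G$ is a simplex, so $\mathcal M$ is a closed face of it.
- **(F3)** Every translation-invariant Gibbs state lies in $\mathcal M$ (Bodineau [2]; Raoufi [14, Theorem 1]).

## 2. Two finite-volume lemmas

**Lemma 2.1 (strong comparison).** *There is $\kappa=\kappa(J)>0$ with the following property. Let $\Delta$ be finite, $\xi\le\xi'$, and $\xi_w<\xi'_w$ at some $w\notin\Delta$. Let $w=v_0,v_1,\dots,v_n$ be a nearest-neighbour path with $v_1,\dots,v_n\in\Delta$. Then $\gamma_\Delta^{\xi'}(\sigma_{v_n})-\gamma_\Delta^{\xi}(\sigma_{v_n})\ge\kappa^n$.*

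*Proof.* Take a monotone coupling and put $d(v)=\mathbb P(\sigma_v<\sigma'_v)$. The conditional probability of plus at a site is nondecreasing in the other spins. It increases by at least some $\kappa>0$ when a nearest neighbour is raised. Hence $d(v_i)\ge\kappa\, d(v_{i-1})$, and $d(v_0)=1$. ∎

Give a finite set $\Lambda$ a total order. Let $(L_v)_{v\in\Lambda}$ be independent logistic variables, so $\mathbb P(L_v\le t)=1/(1+e^{-t})$. Let $\mathcal F_0$ be a $\sigma$-field independent of them. Let $\mathcal F_v$ be generated by $\mathcal F_0$ and $(L_w)_{w\le v}$, and $\mathcal F_{v-}$ by $\mathcal F_0$ and $(L_w)_{w<v}$.

A random configuration $\eta$ is **adapted** if $\eta_{\Lambda^c}$ is $\mathcal F_0$-measurable and each $\eta_v$, $v\in\Lambda$, is $\mathcal F_v$-measurable. Its **excess** is
$$\operatorname{Ex}(\eta)=\mathbb E\Big[H_\Lambda(\eta)+\sum_{v\in\Lambda}L_v\eta_v-F_\Lambda(\eta)\Big].$$

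Let $q_v(\eta)=\gamma^\eta_{\{w\in\Lambda:w\ge v\}}(\sigma_v)$ be the probability of plus at $v$, given the boundary and the earlier spins. The **sampler** with an $\mathcal F_0$-measurable boundary condition $\xi$ is defined recursively by
$$\sigma_v=\mathbf 1\Big\{L_v\le\log\frac{q_v(\sigma)}{1-q_v(\sigma)}\Big\}.$$
It is adapted and has conditional law $\gamma_\Lambda^\xi$. By (F1) it is pointwise nondecreasing in $\xi$.

Write $S$ for Shannon entropy, $I$ for mutual information and $\mathsf h$ for binary entropy. For a cube $B$ define
$$\mathcal K_B(\eta)=\mathbb E[-\log\gamma_B^\eta(\{\eta\})]-S(\eta_B\mid\eta_{\partial B})\ge0 .$$
This is a continuous convex function of the law of $\eta_{B\cup\partial B}$. If it vanishes for all cubes centred at $0$, the law of $\eta$ is Gibbs.

**Lemma 2.2.** *Samplers have excess zero. For adapted $\eta$ put $t_v=\mathbb P(\eta_v=1\mid\mathcal F_{v-})$. Then:*

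(a) $\operatorname{Ex}(\eta)\ge2\sum_{v\in\Lambda}\mathbb E(t_v-q_v(\eta))^2$.

(b) *If $\mathbf b$ is $\mathcal F_0$-measurable and independent of $\eta_{\Lambda^c}$, then $\operatorname{Ex}(\eta)\ge I(\mathbf b;\eta_\Lambda)$.*

(c) $\sum_{v:\,v+B\subset\Lambda}\mathcal K_B(\theta_v\eta)\le C_B\operatorname{Ex}(\eta)$, *with $C_B$ independent of $\Lambda$.*

*Proof.* Among events of probability $t$, the integral of $L_v$ is smallest on its lower $t$-quantile. Therefore
$$\mathbb E[L_v\eta_v\mid\mathcal F_{v-}]\ge\int_0^{t_v}\log\frac y{1-y}\,dy=-\mathsf h(t_v),$$
with equality for samplers. Also, with $q_v=q_v(\eta)$,
$$H_\Lambda(\eta)-F_\Lambda(\eta)=-\log\gamma_\Lambda^\eta(\{\eta\})=-\sum_v\big[\eta_v\log q_v+(1-\eta_v)\log(1-q_v)\big].$$
So $\operatorname{Ex}(\eta)$ is at least the expected sum of the relative entropies of $\mathrm{Bernoulli}(t_v)$ with respect to $\mathrm{Bernoulli}(q_v)$. For samplers equality holds and $t_v=q_v$. Pinsker's inequality gives (a).

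Conditioning reduces entropy, so $\sum_v\mathbb E\,\mathsf h(t_v)\le S(\eta_\Lambda\mid\mathcal F_0)$. For $V\subset\Lambda$ let
$$\mathcal D_V=\mathbb E[-\log\gamma_V^\eta(\{\eta\})]-S(\eta_V\mid\eta_{V^c})\ge0 .$$
Then
$$\operatorname{Ex}(\eta)\ge\mathcal D_\Lambda+S(\eta_\Lambda\mid\eta_{\Lambda^c})-S(\eta_\Lambda\mid\mathcal F_0).$$
The entropy difference is at least $I(\mathbf b;\eta_\Lambda\mid\eta_{\Lambda^c})$, which is at least $I(\mathbf b;\eta_\Lambda)$ by independence. This proves (b).

The chain rule for relative entropy gives $\mathcal D_V\le\mathcal D_\Lambda\le\operatorname{Ex}(\eta)$. Suppose $V$ is a union of disjoint, non-interacting cubes $v_i+B$. Then $\gamma_V^\eta$ is a product, and subadditivity of entropy gives $\mathcal D_V\ge\sum_i\mathcal K_B(\theta_{v_i}\eta)$. All translates of $B$ split into boundedly many such collections. This proves (c). ∎

## 3. Proof of Theorem 4

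Fix a totally irrational $p$ and write $\ell=\ell_p$. Then $\ell$ is injective on $\mathbb Z^3$ and has dense range.

Give $\mathcal P_p$ the topology of weak-* convergence in $L^\infty(\mathbb R)$ of the functions $s\mapsto\mu_s(f)$, for local $f$. It is compact, convex and metrizable. The **profile** of a family is $\rho(s)=\mu_s(\sigma_0)$, so that $\mu_s(\sigma_v)=\rho(s-\ell(v))$. Put
$$\bar\rho(t)=\int_{t-1}^t\rho,\qquad A_R(s,t,\sigma)=\frac1{|Q_R|}\sum_{v\in\Pi_R:\ s-\ell(v)\in[t-1,t)}\sigma_v .$$
The sum contains one site from each column.

**Lemma 3.1.** *Let $\mu$ be extreme in $\mathcal P_p$. For almost every $s$, $\mu_s$-almost surely, $A_R(s,t,\sigma)\to\bar\rho(t)$ for all $t$.*

*Proof.* The measure $ds\,\mu_s(d\sigma)$ is invariant under the maps $(s,\sigma)\mapsto(s-\ell(v),\theta_v\sigma)$. Modulo vertical translations, these give a probability-preserving $\mathbb Z^2$-action on $[t-1,t)\times\Omega$. For fixed $t$, the ergodic theorem shows that $A_R$ converges almost everywhere to $A=\limsup_R A_R$, which has mean $\bar\rho(t)$.

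The function $A$ is invariant, and is tail measurable for fixed $s$. For each $c$, the function $s\mapsto\mu_s(A>c)$ is invariant under a dense set of shifts, so it is almost everywhere constant. If this constant were in $(0,1)$, conditioning on $\{A>c\}$ and on its complement would split $\mu$ in $\mathcal P_p$, by (F2). Hence $A=\bar\rho(t)$ almost everywhere.

This handles all rational $t$ simultaneously. Weyl's equidistribution theorem gives $\limsup_R|A_R(s,t,\sigma)-A_R(s,t',\sigma)|\le|t-t'|$, which handles the other $t$. ∎

**Lemma 3.2 (matching boundary conditions).** *Let $\alpha,\alpha'\in\mathcal G$ satisfy one of the following.*

(i) *$\alpha'=\theta_a\alpha$ for some $a\in\mathbb Z^3$.*

(ii) *Both $\theta_v\alpha$ and $\theta_v\alpha'$ tend to $\mu^\pm$ as $\ell(v)\to\mp\infty$.*

*Then there are $h_R\in[\sqrt R,2\sqrt R]$ and couplings $(\xi,\xi')$ of $\alpha,\alpha'$ such that, for $\Lambda_R=\{v\in\Pi_R:|\ell(v)|\le h_R\}$,*
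$$\sum_{v\in\partial\Lambda_R}\mathbb P(\xi_v\ne\xi'_v)=o(R^2).$$

*Proof.* Fix $\varepsilon>0$. For a cube $B$, let $d_B(\eta,\eta')$ be the expected fraction of $B$ on which the samplers with boundary conditions $\eta,\eta'$ and common noise disagree. Both samplers lie below the all-plus sampler. So if $\eta,\eta'$ both have law $\mu^+$, with any coupling, then
$$\mathbb E\, d_B(\eta,\eta')\le\frac2{|B|}\sum_{v\in B}\big(\gamma_B^{\mathbf 1}(\sigma_v)-\rho^+\big)\le\varepsilon$$
for large $B$. The same bound holds for $\mu^-$.

In case (i), take $\eta\sim\alpha$ and $\eta'=\theta_a\eta$. In case (ii), take any coupling. Let $V_R=\{v\in\Pi_R:|\ell(v)|\le3\sqrt R\}$. Then
$$\limsup_R\frac1{|V_R|}\sum_{v\in V_R}\mathbb E\, d_B(\theta_v\eta,\theta_v\eta')\le\varepsilon .$$
In case (ii) this follows from the hypothesis. In case (i), the limit points of $|V_R|^{-1}\sum_{v\in V_R}\theta_v\alpha$ lie in $\mathcal M$ by (F3), and $\eta\mapsto d_B(\eta,\theta_a\eta)$ is a local function.

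Take a uniformly shifted grid of translates of $B$, separated by corridors whose width is the interaction range. For large $B$ the corridors have density at most $\varepsilon$. Resample both configurations in each cube with common noise. This preserves both laws and gives average disagreement probability at most $2\varepsilon+o(1)$ on $V_R$.

Letting $\varepsilon\to0$ slowly, we obtain $o(R^{5/2})$ expected disagreements in $V_R$. As $h_R$ ranges over the integers in $[\sqrt R,2\sqrt R]$, each site of $V_R$ lies in $\partial\Lambda_R$ for boundedly many values. So some value gives $o(R^2)$ disagreements in $\partial\Lambda_R\cap\Pi_R$. The rest of $\partial\Lambda_R$ has $O(R^{3/2})$ sites. ∎

**Proposition 3.3.** *Let $\mu,\mu'$ be extreme in $\mathcal P_p$. Suppose that $\mu'_s=\theta_a\mu_s$ for some fixed $a$, or that both are fronts. Then $\mu_s\preceq\mu'_s$ for almost every $s$, or $\mu_s\succeq\mu'_s$ for almost every $s$.*

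*Proof.* **Step 1: the maximum and minimum are almost optimal.** Fix a typical $s_0$ and apply Lemma 3.2 to $\mu_{s_0},\mu'_{s_0}$. Order $\Lambda=\Lambda_R$ by increasing $\ell$. Let $\sigma,\sigma'$ be the samplers with boundary conditions $\xi,\xi'$ and common noise. Their laws are $\mu_{s_0}$ and $\mu'_{s_0}$.

The configurations $\sigma\vee\sigma'$ and $\sigma\wedge\sigma'$ are adapted, and
$$H_\Lambda(\sigma\vee\sigma')+H_\Lambda(\sigma\wedge\sigma')\le H_\Lambda(\sigma)+H_\Lambda(\sigma').$$
Therefore
$$\operatorname{Ex}(\sigma\vee\sigma')+\operatorname{Ex}(\sigma\wedge\sigma')\le\mathbb E\big[F_\Lambda(\xi)+F_\Lambda(\xi')-F_\Lambda(\xi\vee\xi')-F_\Lambda(\xi\wedge\xi')\big]=o(R^2).$$
Put $\Delta_v=q_v(\sigma\vee\sigma')-\max\{q_v(\sigma),q_v(\sigma')\}$. Lemma 2.2(a) gives
$$\sum_{v\in\Lambda}\mathbb E\Delta_v^2=o(R^2). \tag{3.1}$$

**Step 2: discrepancies propagate.** Fix $y\in\mathbb Z^3$ with $0<\ell(y)\le1$. Since $\ell(e_3)\ge\ell(y)$, there is a nearest-neighbour path from $0$ through $e_3$ to $y$ whose sites other than $0$ lie in $\{\ell\ge\ell(y)\}$. Let $v=w+y$, and suppose that the translate of this path by $w$ lies in $\Lambda$. Lemma 2.1 gives $c_y>0$ such that
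$$\sigma_w>\sigma'_w\quad\Longrightarrow\quad q_v(\sigma\vee\sigma')\ge q_v(\sigma')+2c_y .$$
On the $\mathcal F_{v-}$-measurable event $\{\sigma_w>\sigma'_w,\ \Delta_v<c_y\}$ we thus have $q_v(\sigma)\ge q_v(\sigma')+c_y$. On that event $\sigma_v\ge\sigma'_v$, with strict inequality with conditional probability at least $c_y$.

**Step 3: passing to the limit.** Take a vague subsequential limit of the measures
$$\frac1{|Q_R|}\sum_{w\in\Pi_R}\delta_{s_0-\ell(w)}\otimes\operatorname{Law}(\theta_w\sigma,\theta_w\sigma')$$
on $\mathbb R\times\Omega^2$. By Weyl's theorem it has the form $ds\,\pi_s$, and $\pi_s$ satisfies (1.1). For almost every choice of $s_0$, the ergodic theorem for the circle rotation shows that $\pi_s$ couples $\mu_s$ and $\mu'_s$. By (3.1) and Step 2, for almost every $s$ and all $y$ with $0<\ell(y)\le1$,
$$\pi_s(\sigma_0>\sigma'_0,\ \sigma_y<\sigma'_y)=0,\qquad \pi_s(\sigma_0>\sigma'_0,\ \sigma_y>\sigma'_y)\ge c_y\,\pi_s(\sigma_0>\sigma'_0). \tag{3.2}$$

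Let $E^+=\{s:\pi_s(\sigma_0>\sigma'_0)>0\}$. By (3.2), up to null sets, $E^+-\tau\subset E^+$ for a dense set of $\tau\in(0,1]$. So $E^+$ is null or contains almost all of a left half-line.

For almost every $s\in E^+$, (3.2) shows that the following event has positive probability: $\sigma\ge\sigma'$ on the layer $\{0<\ell\le1\}$, with strict inequality at some site with $0<\ell<1$. On this event the strict inequalities almost surely have positive density in the layer. Indeed, the ergodic average of an indicator is almost surely positive on its event; apply this to the discrepancies at sites with $s-\ell(v)$ in a rational interval. Lemma 3.1 with $t=s$ now gives $\bar\rho(s)>\bar\rho'(s)$.

Define $E^-$ by exchanging $\sigma$ and $\sigma'$. Then $\bar\rho<\bar\rho'$ almost everywhere on $E^-$, so $E^+\cap E^-$ is null. By the half-line property, one of $E^\pm$ is null. By (1.1), $\pi_s$ is then a monotone coupling. ∎

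*Proof of Theorem 4.* Let $\mu$ be extreme, and choose $\tau_n\downarrow0$ in $\ell(\mathbb Z^3)$. By Proposition 3.3, after passing to a subsequence and possibly flipping spins, $\mu_{s+\tau_n}\succeq\mu_s$ almost everywhere. Iteration and continuity of translations in $L^1_{\rm loc}$ give $\mu_{s+\tau}\succeq\mu_s$ almost everywhere, for every $\tau>0$.

So $\mu$ has a nondecreasing right-continuous version, which satisfies (1.1) for all $s$. Its limits $\mu_{\pm\infty}$ are translation invariant and hence lie in $\mathcal M$. If $\mu$ is constant, extremality makes it $\mu^+$ or $\mu^-$.

Otherwise $\bar\rho(s)>\rho^-$ for large $s$. Consider the increasing event that the lower density of plus spins in $\{0<\ell\le1\}$ exceeds $\rho^-$. By Lemma 3.1 it has $\mu_s$-probability one for almost all large $s$, and hence $\mu_{+\infty}$-probability one. It has $\mu^-$-probability zero, by the same lemma applied to the constant family $\mu^-$. Thus $\mu_{+\infty}=\mu^+$. Likewise $\mu_{-\infty}=\mu^-$, so $\mu$ is a front.

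Finally let $\mu,\mu'$ be fronts. By Proposition 3.3, the closed sets
$$\{\tau:\rho(\cdot+\tau)\ge\rho'\text{ a.e.}\},\qquad\{\tau:\rho(\cdot+\tau)\le\rho'\text{ a.e.}\}$$
cover $\mathbb R$. Neither is all of $\mathbb R$, because of the limits at infinity. By connectedness they meet. At a common $\tau$, the families $\mu_{\cdot+\tau}$ and $\mu'$ are comparable and have the same profile. By (F1) they coincide. ∎

## 4. Fronts exist only for a null set of slopes

**Proposition 4.1.** *The set $E$ of totally irrational slopes admitting a front is Lebesgue-null.*

### 4.1 A convex surface tension

Let $\Lambda=[-R,R]^3\cap\mathbb Z^3$ and $\Lambda'=[-2R,2R]^3\cap\mathbb Z^3$. Fix an order on $\Lambda'$ in which $\Lambda'\setminus\Lambda$ comes first. Adaptedness and excess will refer to $\Lambda$, with the noise in $\Lambda'\setminus\Lambda$ included in $\mathcal F_0$. A sampler in $\Lambda'$ is then also a sampler in $\Lambda$.

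For an adapted field $u:\Lambda\cup\partial\Lambda\to[-M,M]$, put $u^{[s]}=\mathbf 1\{u\le s\}$ and
$$\mathcal C(u)=\mathbb E\Big[\sum_{\{v,w\}\cap\Lambda\ne\emptyset}J_{vw}|u_v-u_w|-\sum_{v\in\Lambda}L_vu_v\Big].$$
This functional is convex. Since $\mathbb EL_v=0$, integration over levels gives
$$\mathcal C(u)=\int_{-M}^M\Big(\operatorname{Ex}(u^{[s]})+\mathbb EF_\Lambda(u^{[s]})\Big)\,ds. \tag{4.1}$$

Let $\omega^-\le\omega^+$ be the samplers in $\Lambda'$ with all-minus and all-plus boundary conditions. Call $v$ **active** if $\omega_v^-<\omega_v^+$. For a slope $r$ and $M>\max_{\partial\Lambda}|\ell_r|$, define on $\partial\Lambda$
$$\zeta^r_v=\begin{cases}-M&\text{if }\omega_v^-=1,\\ \ell_r(v)&\text{if $v$ is active},\\ M&\text{if }\omega_v^+=0,\end{cases}\qquad\qquad \mathcal V(r)=\int_{-M}^M\mathbb EF_\Lambda\big((\zeta^r)^{[s]}\big)\,ds .$$
The boundary condition $(\zeta^r)^{[s]}$ equals $\omega^+$ on $\{\ell_r\le s\}$ and $\omega^-$ elsewhere.

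By (4.1), every adapted field with boundary values $\zeta^r$ satisfies $\mathcal C(u)\ge\mathcal V(r)$. Equality is attained, because the samplers for $(\zeta^r)^{[s]}$ increase with $s$ and so form the level sets of such a field. Since $\zeta^r$ is affine in $r$, the function $\mathcal V$ is convex.

By spin-flip symmetry, $\mathbb EF_\Lambda(\omega^+)=\mathbb EF_\Lambda(\omega^-)=:f_0$. The integrand defining $\mathcal V$ differs from $f_0$ by $O(R^2)$, and equals $f_0$ when $|s|>\max_{\partial\Lambda}|\ell_r|$. Hence
$$T_R(r)=\frac{\mathcal V(r)-2Mf_0}{|\Lambda|}$$
is independent of $M$, convex on $\mathbb R^2$, and bounded in absolute value by $C(1+|r|)$. Fix a subsequence of $R$ along which $T_R$ converges pointwise to a convex function $T$. All $R$ below belong to this subsequence.

### 4.2 Three nearby fronts

Suppose that $E$ has positive outer measure. For each $r\in E$ choose a front, with profile $\rho_r$.

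Almost every point of an arbitrary planar set is a point of outer density one for that set. Apply this to the sets $\{r\in E:\rho_r\in O\}$, where $O$ ranges over a countable base of $L^1_{\rm loc}(\mathbb R)$. Also, by Alexandrov's theorem, $T$ is twice differentiable almost everywhere. So we can choose $p\in E$ with two properties.

- For every neighbourhood $O$ of $\rho_p$, the set $\{r\in E:\rho_r\in O\}$ has outer density one at $p$.
- For some affine $T^0$ and some $A_0$, we have $0\le T(r)-T^0(r)\le A_0|r-p|^2$ near $p$.

Consequently there are $g\to0$ and slopes $p_1,p_2\in E$, all depending on an index $j\to\infty$, such that
$$p-p_i=g\,(e_i+o(1)),\qquad \rho_{p_i}\to\rho_p\ \text{ in }L^1_{\rm loc}\qquad(i=1,2). \tag{4.2}$$
Put $p_3=p$, $\ell_i=\ell_{p_i}$ and $\rho_i=\rho_{p_i}$. Write $\ell,\rho,\mu$ for the linear form, profile and front at $p$. Take $M=C_0R$, with $C_0$ so large that $|\ell_i|\le M/2$ on $\Lambda'$.

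Couple the states of the $i$th front so that they are pointwise nondecreasing and right-continuous in $s$. This is possible by (F1) for finitely many $s$, by compactness for rational $s$, and then by right limits. Take these couplings independent of the noise. Use them as boundary conditions for samplers in $\Lambda'$, all driven by the noise that defines $\omega^\pm$.

For each $i$ these samplers increase with $s$, and they still have the laws of the $i$th front. For $-M\le s<M$ they are therefore the level sets $(u^i)^{[s]}$ of an adapted field $u^i$ with values in $[-M,M]$. These level sets have zero excess and lie between $\omega^-$ and $\omega^+$.

At an inactive site, the three fields all equal $M$ or all equal $-M$. For $v\in\Lambda\cup\partial\Lambda$ and $0\le K<M/2$,
$$\mathbb P\big(v\text{ active},\ |u^i_v-\ell_i(v)|>K\big)\le\big(\mathbb E\omega_v^+-\rho_i(K)\big)+\big(\rho_i(-K)-\mathbb E\omega_v^-\big). \tag{4.3}$$
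Here $\mathbb E\omega_v^\pm\to\rho^\pm$ uniformly as $R\to\infty$. Thus, for fixed $j$,
$$\sum_{v\in\partial\Lambda}\mathbb E|u^i_v-\zeta_v^{p_i}|=o(R^3),\qquad\text{and so}\qquad \mathcal C(u^i)\le\mathcal V(p_i)+o(R^3). \tag{4.4}$$

### 4.3 Cheap deformations

Let $\mathcal I\subset\{1,2,3\}$ have $m\ge2$ elements. Write $\bar u$ and $\bar p$ for the averages of $u^i$ and $p_i$ over $\mathcal I$. Call $\Psi:\mathbb R^{\mathcal I}\to\mathbb R$ **admissible** if it vanishes on the diagonal, $|\Psi|\le1/g$, and
$$|\Psi(y)-\Psi(y')|\le\frac1m\sum_{i\in\mathcal I}|y_i-y'_i| .$$
We allow $\Psi$ to be random and $\mathcal F_0$-measurable. Put $A=8A_0+1$.

**Lemma 4.2.** *Fix a large $j$. For all large $R$ and all admissible $\Psi$, the field $W$ equal to $\bar u+\Psi((u^i)_{i\in\mathcal I})$ in $\Lambda$ and to $\zeta^{\bar p}$ on $\partial\Lambda$ satisfies*
$$\int_{-M}^M\operatorname{Ex}(W^{[s]})\,ds\le Ag^2|\Lambda| .$$

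*Proof.* Define $\widetilde W^\pm=\bar u\pm\Psi((u^i))$ on $\Lambda\cup\partial\Lambda$. These fields are adapted. Comparison with the diagonal points $\pm(M,\dots,M)$ gives $|\Psi|\le M-|\bar u|$, so they take values in $[-M,M]$.

For increments $\delta$ across an edge,
$$|\delta\widetilde W^+|+|\delta\widetilde W^-|=2\max\{|\delta\bar u|,|\delta\Psi|\}\le\frac2m\sum_i|\delta u^i| .$$
In the linear term of $\mathcal C$, the contributions of $\pm\Psi$ cancel. Hence
$$\mathcal C(\widetilde W^+)+\mathcal C(\widetilde W^-)\le\frac2m\sum_i\mathcal C(u^i).$$

Let $W^\pm$ be obtained by replacing the boundary values by $\zeta^{\bar p}=\frac1m\sum_i\zeta^{p_i}$. By (4.4) and $|\Psi|\le1/g$, this changes $\mathcal C$ by $o(R^3)$, uniformly in $\Psi$. By (4.1) and (4.4),
$$\sum_\pm\int_{-M}^M\operatorname{Ex}\big((W^\pm)^{[s]}\big)ds\le2|\Lambda|\Big(\frac1m\sum_iT_R(p_i)-T_R(\bar p)\Big)+o(R^3).$$
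Since $|p_i-p|\le2g$, the bracket has limit at most $4A_0g^2$. Both terms on the left are nonnegative, and $W=W^+$. ∎

For each $j$ now fix $R=R_j$ so large that Lemma 4.2 holds for every $\mathcal I$ and $gR\ge j$. Limits below are as $j\to\infty$.

### 4.4 The three fields agree locally

Let $v$ be uniform in $\Lambda$ and independent of everything else. For $y\in\mathbb Z^3$ put
$$X^i_y=u^i_{v+y}-\ell_i(v),$$
defined arbitrarily on the negligible event $v+y\notin\Lambda$.

**Lemma 4.3.** *For $i=1,2$, every $y$ and every $\varepsilon>0$,*
$$\mathbb P\big(v+y\text{ active},\ |X^i_y-X^3_y|>\varepsilon\big)\to0 .$$

*Proof.* Pass to a subsequence along which $(X^i,X^3)$ converges in law to a pair $(U,U')$ of $[-\infty,\infty]$-valued fields. By (4.2) and (4.3), $X^i_y$ and $X^3_y$ are tight on the event that $v+y$ is active. Off that event they tend to the same infinity. So it suffices to prove $U=U'$. We know that:

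- $U_y$ and $U'_y$ are both finite or are equal;
- $\mathbb P(U_0\le s)=\mathbb P(U'_0\le s)=\rho(s)$;
- the process $(U_y-\ell(y),U'_y-\ell(y))_y$ is stationary.

**Step 1: the level sets of $U\vee U'$ and $U\wedge U'$ are Gibbs.** Fix an integer $K\ge1$ and a sign. For $\tau\in\mathbb R$ let
$$\Phi_\tau(a,a')=\frac{a+a'}2\pm\frac12\operatorname{dist}(a-a'-\tau,\,2K\mathbb Z).$$
Up to an additive constant of size at most $K/2$, this is the average plus an admissible function for $\mathcal I=\{i,3\}$. Moreover,
$$\Phi_\tau(u^i_{v+y},u^3_{v+y})=\ell_{\bar p}(v)+\Phi_{\tau-\ell_i(v)+\ell_3(v)}(X^i_y,X^3_y).$$

Apply Lemmas 4.2 and 2.2(c), and integrate $\tau$ over a period. For each $v$ with $v+(B\cup\partial B)\subset\Lambda$, change variables in $\tau$ and $s$ using the last identity. The other $v$ form a vanishing fraction of $\Lambda$. By convexity and continuity of $\mathcal K_B$, for every fixed $s_1$,
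$$\int_0^{2K}\!\!\int_{-s_1}^{s_1}\mathcal K_B\big(\mathbf 1\{\Phi_\tau(X^i,X^3)\le s\}\big)\,ds\,d\tau\le2KC_BAg^2+o(1)\to0 .$$

The function $\Phi_\tau$ extends continuously to $\pm(\infty,\infty)$. By Fatou's lemma, the law of $\mathbf 1\{\Phi_\tau(U,U')\le s\}$ is Gibbs for almost every $(\tau,s)$. Now let $\tau\to0$ and then $K\to\infty$. Depending on the sign, $\Phi_\tau$ tends to the maximum or the minimum. Since $\mathcal G$ is closed, the level sets of $U\vee U'$ and $U\wedge U'$ have Gibbs laws for almost every $s$. By stationarity, these laws form two planar families of slope $p$.

**Step 2: identifying the two families.** Their profiles $\rho^\vee,\rho^\wedge$ take values in $[\rho^-,\rho^+]$ and satisfy $\rho^\vee+\rho^\wedge=2\rho$. So both tend to $\rho^\pm$ at $\pm\infty$.

By Choquet's theorem, each family is a mixture of extreme points of $\mathcal P_p$. By Theorem 4, every extreme profile has limits at $\pm\infty$, and only the shifts of $\rho$ have these particular limits. Dominated convergence therefore gives probability measures $\lambda^\vee,\lambda^\wedge$ on $\mathbb R$ with
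$$\rho^\vee=\rho*\lambda^\vee,\qquad\rho^\wedge=\rho*\lambda^\wedge .$$
Put $\lambda=\frac12(\lambda^\vee+\lambda^\wedge)$. The nonzero finite positive measure $d\rho$ satisfies $d\rho=d\rho*\lambda$. Its Fourier transform is nonzero near $0$, so $\hat\lambda=1$ near $0$, and hence $\lambda=\delta_0$.

Thus $U_0\vee U'_0$ and $U_0\wedge U'_0$ have the same law, which forces $U_0=U'_0$ almost surely. Stationarity gives $U=U'$. ∎

### 4.5 Storing information in the interface

Fix $k>0$ and put $h=k/12$. Define on $\mathbb R^2$
$$\chi(y)=\tfrac13\min\Big\{\tfrac14,\ \operatorname{dist}_\infty\big(y,\mathbb R^2\setminus[0,1]^2\big)\Big\}.$$
Let $\mathbf b=(b_c)_{c\in\mathbb Z^2}$ be independent fair bits, independent of everything so far and included in $\mathcal F_0$. Set
$$\psi(y)=k\sum_cb_c\,\chi(y/k-c),\qquad \Psi(y_1,y_2,y_3)=\psi(y_1-y_3,\,y_2-y_3).$$
The function $\psi$ vanishes at $0$, is $\frac13$-Lipschitz for the sup norm, and equals $hb_c$ on $k(c+[\frac14,\frac34]^2)$. So $\Psi$ is admissible for $\mathcal I=\{1,2,3\}$ and large $j$.

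Let $W$ be the field of Lemma 4.2. It involves only finitely many bits, and its boundary values are independent of them. Lemma 2.2(b) gives
$$\int_{-M}^MI\big(\mathbf b;W^{[s]}_\Lambda\big)\,ds\le Ag^2|\Lambda|. \tag{4.5}$$
We show that the bits can be read from the level sets.

**Cells.** For $v=(x,z)$ put
$$Gx=\big(\ell_1(v)-\ell_3(v),\ \ell_2(v)-\ell_3(v)\big).$$
By (4.2), $G=g(\mathrm{Id}+o(1))$. Say that $v$ belongs to the cell $c=c(v)$ if $Gx\in k(c+[\frac13,\frac23]^2)$. Let $\Lambda^*$ be the set of sites of $\Lambda$ that belong to a cell.

Since $1\ll k/g\ll R$, we have $|\Lambda^*|/|\Lambda|\to\frac19$. For large $j$, each cell contains at most $k^2/g^2$ columns.

**The local picture.** Let $v$ be uniform in $\Lambda^*$ and $t$ uniform in $[0,1)$, independently of each other and of the rest. Lemma 4.3 still holds for this $v$, because $\Lambda^*$ has positive density. Fix $y$. On the event that $v+y$ is active, that lemma gives
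$$\big(u^1_{v+y}-u^3_{v+y},\ u^2_{v+y}-u^3_{v+y}\big)=Gx+o_{\mathbb P}(1),$$
and consequently
$$W_{v+y}-\ell_{\bar p}(v)=X^3_y+hb_{c(v)}+o_{\mathbb P}(1).$$
At inactive sites $W=u^3=\pm M$. Since $t$ is uniform, the configurations
$$\theta_vW^{[\ell_{\bar p}(v)+t]}\qquad\text{and}\qquad\mathbf 1\{X^3\le t-hb_{c(v)}\} \tag{4.6}$$
agree on any fixed finite set with probability tending to one. Given $(v,t,\mathbf b)$, the second has law $\mu_{t-hb_{c(v)}}$ on that set, provided the translated set lies in $\Lambda$.

**Reading a bit.** Since $\mu$ is a front, there is $t_0$ with $\bar\rho(t_0)>\bar\rho(t_0-h)$. For $b\in\{0,1\}$ and almost every $t$, Lemma 3.1 gives, $\mu_{t-hb}$-almost surely,
$$A_n(t,t_0,\sigma)=A_n(t-hb,\,t_0-hb,\,\sigma)\longrightarrow\bar\rho(t_0-hb)\qquad(n\to\infty).$$
Guess $b$ by comparing $A_n(t,t_0,\sigma)$ with the midpoint of the two limits. Fix $n$, independently of $j$, so that the error probability averaged over $t$ is below $1/10$. This test looks only at a fixed finite set of sites.

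Apply the test to the first configuration in (4.6), guessing arbitrarily if the window leaves $\Lambda$. For large $j$ it recovers $b_{c(v)}$ with error probability at most $1/5$, on average over $(v,t)$. Fano's inequality and concavity of $\mathsf h$ give
$$\frac1{|\Lambda^*|}\sum_{v\in\Lambda^*}\int_0^1I\Big(b_{c(v)};W_\Lambda^{[\ell_{\bar p}(v)+t]}\Big)dt\ \ge\ c_0:=\log2-\mathsf h(1/5)>0. \tag{4.7}$$

**The contradiction.** For fixed $s$, each column contains at most one $v$ with $s-\ell_{\bar p}(v)\in[0,1)$. Independence of the bits gives $\sum_cI(b_c;\,\cdot\,)\le I(\mathbf b;\,\cdot\,)$. Combining (4.7) with (4.5), for large $j$,
$$\frac{c_0}{10}|\Lambda|\ \le\ \frac{k^2}{g^2}\int_{-M}^M\sum_cI\big(b_c;W_\Lambda^{[s]}\big)\,ds\ \le\ Ak^2|\Lambda| .$$
Neither $A$ nor $c_0$ depends on $k$. Choosing $k^2<c_0/(10A)$ gives a contradiction. This proves Proposition 4.1. ∎

The dimension enters in the last display. On $\mathbb Z^d$ a cell would contain about $(k/g)^{d-1}$ columns, and for $d\ge4$ there would be no contradiction.

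## 5. Proofs of Theorems 1–3

*Proof of Theorem 1.* Let $N$ be the union of $E$ with the slopes that are not totally irrational. It is null by Proposition 4.1. For $p\notin N$, Theorem 4 leaves only the constants $\mu^\pm$ as extreme points of $\mathcal P_p$. The Krein–Milman theorem finishes the proof. ∎

From now on $p\notin N$ and $\ell=\ell_p$.

*Proof of Theorem 2.* Take any vague subsequential limit of the measures
$$\frac1{|Q_n|}\sum_{v\in\Pi_n}\delta_{(s_n-\ell(v),\ \theta_v\alpha_n)}$$
on $\mathbb R\times\operatorname{Prob}(\Omega)$. By Weyl's theorem it has the form $ds\,m_s(d\alpha)$. It is invariant under $(s,\alpha)\mapsto(s-\ell(a),\theta_a\alpha)$. Since $h_n\to\infty$, it is supported on $\mathbb R\times\mathcal G$.

The barycentres of the measures $m_s$ thus form a planar family, so they lie in $\mathcal M$ by Theorem 1. Since $\mathcal M$ is a closed face of $\mathcal G$, we have $m_s(\mathcal M)=1$ for almost every $s$. Now integrate $\varphi(s)\operatorname{dist}(\alpha,\mathcal M)$, where $\varphi\ge\mathbf 1_{[-K,K]}$ is continuous and compactly supported. ∎

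*Proof of Theorem 3.* (1) The measure $\gamma_n$ fixes plus spins on $P_n=\{\ell\le-f_n\}$ and minus spins on $N_n=\{\ell\ge f_n\}$. Fix $a$ with $\ell(a)>0$. The Lipschitz constant of $f_n$ tends to zero, so for large $n$
$$P_n-a\subset P_n,\qquad N_n-a\supset N_n .$$
Conditioning on the spins outside $D_n\cap(D_n-a)$ and using (F1) gives $\theta_a\gamma_n\preceq\gamma_n$.

Hence any limit point $\alpha$ of $\theta_{v_n}\gamma_n$ is a Gibbs state with $\theta_a\alpha\preceq\alpha$ whenever $\ell(a)>0$. The monotone limits
$$\mu_s=\lim_{-\ell(a)\,\downarrow\, s}\theta_a\alpha$$
form a right-continuous planar family with $\mu_{-1}\preceq\alpha\preceq\mu_1$. By Theorem 1, $\alpha\in\mathcal M$. Point reflection combined with spin flip gives $\gamma_n(\sigma_0)=\frac12$. Therefore $\gamma_n\to\frac12(\mu^++\mu^-)$.

(2) Let $\mathbb H=\{\ell>0\}$ and $\xi=\mathbf 1\{\ell\le0\}$. As finite sets $V$ increase to $\mathbb H$, the measures $\gamma_V^\xi$ increase to a limit $\nu$. It is the minimal Gibbs state in $\mathbb H$ with plus spins outside, so it is extremal and tail trivial. Since $\nu\succeq\gamma^\xi_{D_n\cap\mathbb H}\succeq\gamma_n$, part (1) gives $\nu\succeq\frac12(\mu^++\mu^-)$.

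A monotone coupling then yields a probability measure $\nu'\ll\nu$ with $\nu'\succeq\mu^+$. Tail triviality implies $\nu'(\sigma_v)-\nu(\sigma_v)\to0$ as $v\to\infty$. Thus
$$\liminf_{K\to\infty}\nu(\sigma_{Ke_3})\ge\rho^+ .$$

Seen from $-h_ne_3$, the set $P_n$ converges locally to $\mathbb H^c$ and $N_n$ recedes to infinity. So every limit point of $\theta_{-h_ne_3}\gamma_n$ is a Gibbs state in $\mathbb H$ with plus spins outside, and dominates $\nu$.

Put $m_n(z)=\gamma_n(\sigma_{ze_3})$. For integers $K_n\to\infty$ growing slowly enough, the previous paragraph and part (1) give $m_n(K_n-h_n)\to\rho^+$. By symmetry, $m_n(h_n-K_n)\to\rho^-$. Part (1) also gives
$$\max_{|z|\le h_n-K_n}|m_n(z+1)-m_n(z)|\to0 .$$
So for each $\lambda\in[0,1]$ there are $z_n$ in this range with $m_n(z_n)\to\lambda\rho^++(1-\lambda)\rho^-$. By part (1) again,
$$\theta_{z_ne_3}\gamma_n\to\lambda\mu^++(1-\lambda)\mu^- .$$
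These are finite-volume Gibbs measures with deterministic boundary conditions. Along a subsequence their domains increase to $\mathbb Z^3$. ∎
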